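\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\thesection.\Alph{subsection}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{remark}
\newtheorem{rmk}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Soliton resolution and stability of standing waves for a NLS equation with several concentrated nonlinearities in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

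\begin{abstract}
We study the Schr\"odinger equation in $\R^3$ with power nonlinearities concentrated at $N$ points, for finite energy data of any size. Every bounded solution splits into a free wave, a standing wave with time-dependent parameters, and a remainder that vanishes in the energy norm, provided that no subset of the centres carries two standing waves with different frequencies and disjoint charges. This finite-dimensional condition is also necessary if the resolution is to hold for all subsets of the centres. It is always satisfied for $N\le3$, and for every $N$ it is satisfied for almost all positions of the centres. For each $N\ge4$ there are configurations for which soliton resolution is false. Under the same condition we prove that, for an isolated standing wave of positive frequency, orbital stability, asymptotic stability and local minimality of the energy at fixed mass are equivalent. No spectral hypothesis or Fermi golden rule is assumed.
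\end{abstract}

\section{Introduction}

Adami, Noja and Ortoleva \cite{ANO} studied the three-dimensional Schr\"odinger equation with a focusing nonlinearity concentrated at one point. For powers $\sigma<1/\sqrt2$ they proved that a small localized perturbation of a standing wave evolves into a standing wave plus a free wave. The soliton resolution conjecture predicts the same outcome without any smallness. With several centres the question becomes richer, because the model then has excited states and the wave can oscillate between the centres. Here we prove the resolution for any number of centres, and we identify the obstruction that makes it fail in exceptional configurations.

We first describe the model, which is that of \cite{ADFT} with an optional linear term. Let $y_1,\dots,y_N\in\R^3$ be distinct points, and put
\[
G_\lambda(x)=\frac{e^{-\lambda|x|}}{4\pi|x|},\qquad G^j_\lambda(x)=G_\lambda(x-y_j).
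\]
The space of finite energy states is
\[
V=\Big\{u\in L^2(\R^3):\ u=\phi+\sum_jq_jG_0^j,\ \ \phi\in L^6,\ \nabla\phi\in L^2,\ q\in\C^N\Big\}.
\]
The numbers $q_j$ are the \emph{charges} of $u$. We use the \emph{energy norm} of \cite{ANO} and the Hilbert norm of $V$:
\[
\|u\|_E^2=\|\nabla\phi\|_2^2+|q|^2,\qquad \|u\|_V^2=\|u\|_E^2+\|u\|_2^2 .
\]
The evolution is given by
\begin{equation}\label{nls}
i\partial_tu=-\Delta\phi,\qquad \lim_{x\to y_j}(u-q_jG_0^j)=f_j(q_j),\qquad f_j(z)=(a_j-\nu_j|z|^{2\sigma_j})z,
\end{equation}
where $a_j\in\R$, $\nu_j\in\R\setminus\{0\}$ and $\sigma_j>0$ are arbitrary. We call the list $(y_j,a_j,\nu_j,\sigma_j)_{j\le N}$ a \emph{system}. A \emph{subsystem} is obtained by deleting some of the centres, possibly none.

The flow conserves the mass $M(u)=\|u\|_2^2$ and the energy $E$ defined in \eqref{energy}. A solution on $[0,\infty)$ is \emph{bounded} if $\sup_{t\ge0}\|u(t)\|_V<\infty$. All solutions are global and bounded if each centre is either defocusing ($\nu_j<0$) or subcritical ($\sigma_j<1$).

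A \emph{standing wave} is a solution $e^{i\omega t}\Phi$ with $\Phi\in V$. We use the same name for the profile $\Phi$, and denote by $\M$ the set of all profiles, including $0$. Two nonzero standing waves are \emph{disjoint} if their frequencies differ and no centre carries a nonzero charge for both. The nonlinearity sees only the charges, so the sum of two disjoint standing waves is an exact solution. We call a system \emph{regular} if none of its subsystems has two disjoint standing waves. Regularity involves only the finite-dimensional equation \eqref{stat} below. Our main result says that it is the only condition needed.

\begin{main}[Soliton resolution]\label{A}
\leavevmode
\begin{itemize}
\item[(a)] Let $u$ be a bounded solution of a regular system. There are $u_+\in H^1(\R^3)$ and a set $\Omega\subset\M$, compact and connected in the energy norm, such that
\begin{equation}\label{res}
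u(t)=\Phi(t)+e^{it\Delta}u_++r(t),\qquad \Phi(t)\in\Omega,\qquad \lim_{t\to\infty}\|r(t)\|_E=0 .
\end{equation}
Every $\Phi\in\Omega$ satisfies $E(\Phi)=E(u(0))-\frac12\|\nabla u_+\|_2^2$ and $M(\Phi)\le M(u(0))$.
\item[(b)] If a system is not regular, then \eqref{res} fails for a bounded solution of one of its subsystems.
\item[(c)] If all the $\sigma_j$ are irrational, then (a) holds without regularity, with $\M$ enlarged to include the finite sums of pairwise disjoint standing waves.
\end{itemize}
\end{main}

\begin{main}[Regular systems]\label{B}
\leavevmode
\begin{itemize}
\item[(a)] Every system with $N\le3$ is regular.
\item[(b)] For any $N$ and any $a_j,\nu_j,\sigma_j$, the system is regular for all $(y_1,\dots,y_N)$ outside a closed null subset of $\R^{3N}$.
\item[(c)] For every $N\ge4$, any $N$ identical focusing centres can be placed so that \eqref{res} fails for a bounded solution.
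\end{itemize}
\end{main}

For almost every system the frequency of $\Phi(t)$ and the moduli $|q_j(t)|$ also converge (Proposition \ref{freq}).

We turn to stability. Let $\mathscr O(\Phi)=\{e^{i\theta}\Phi:\theta\in\R\}$, and measure distances in $\|\cdot\|_V$. The standing wave $\Phi$ is \emph{orbitally stable} if, for each $\ep>0$, all solutions starting close enough to $\mathscr O(\Phi)$ stay within $\ep$ of it for all $t\ge0$. It is \emph{asymptotically stable} if these solutions also satisfy \eqref{res} with $\Omega$ within $\ep$ of $\mathscr O(\Phi)$. It is a \emph{local minimizer} if $E(v)\ge E(\Phi)$ for all $v$ near $\Phi$ with the same mass. The minimizer is \emph{strict} if equality holds only on $\mathscr O(\Phi)$.

\begin{main}[Orbital and asymptotic stability]\label{C}
Let $\Phi\ne0$ be a standing wave of a regular system, with frequency $\omega>0$.
\begin{itemize}
\item[(a)] If $\Phi$ is a strict local minimizer, it is orbitally stable.
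\item[(b)] If $\Phi$ is orbitally stable, it is asymptotically stable and it is a local minimizer.
\item[(c)] If $\Phi$ is real and changes sign, it is orbitally unstable.
\end{itemize}
If $\mathscr O(\Phi)$ is isolated among the standing waves of the same mass, then orbital stability, asymptotic stability and local minimality are equivalent.
\end{main}

Previous convergence results for these models are perturbative. They use modulation equations and dispersive estimates for the linearization; see \cite{BKKS} in dimension one and \cite{ANO,ANO2} in dimension three. The subject is reviewed in \cite{Te}. The suppression of beating between two nonlinear centres on the line was observed numerically in \cite{CFN}. For general nonlinear Schr\"odinger equations, Tao \cite{Tao} and Liu and Soffer \cite{LS} separate a free wave from large solutions, but the remaining part is not identified with standing waves. Theorem \ref{C}(a) is the classical energy method \cite{CL,GSS}. Its converse for excited states has been obtained in other models under Fermi golden rule hypotheses \cite{Cu,CM}, and we borrow from \cite{CM} the idea of deducing it from resolution by comparing energies.

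The closest work is that of A.~I.~Komech and A.~A.~Komech on the Klein--Gordon field coupled to one or several oscillators \cite{KK1,KK2}; see also \cite{Ko,Co}. They prove global attraction to standing waves by passing to limit trajectories and applying the Titchmarsh convolution theorem to their time spectrum. Multifrequency counterexamples for that equation appear in \cite{KK2}. We follow their scheme at the beginning and at the end of the proof. It requires a compact spectrum, whereas for the Schr\"odinger equation radiation only confines the spectrum to a half-line. For this reason the Schr\"odinger case is listed as open in \cite{KKo}, even for one oscillator. The difficulty is real: a linear point interaction with a suitable time-periodic strength has nonradiating solutions with infinitely many frequencies \cite{CCLR}.

Our main step is to prove that the spectrum is compact. The charges of a limit solution are holomorphic in the upper half-plane of time. A unique continuation estimate shows that they are analytic across the real axis, even at their zeros. The power law then continues them downwards, with at worst singularities $(z-z_0)^\beta$. The boundary condition contains a half-derivative, which shifts $\beta$ by $\frac12$, while the nonlinearity shifts it by an integer. So no singularity can occur, and the charges are entire of exponential type. If the lowest and the highest frequency differ, they produce two disjoint standing waves of a subsystem.

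The results have the following limits. The remainder in \eqref{res} vanishes in the energy norm, hence in $L^p$ for $2<p<3$. We claim neither a rate nor decay in $L^2$, so we do not exclude slowly spreading mass of zero energy, which occurs in other models \cite{So}. For $N\ge2$ we do not prove that $\Omega$ lies in a single orbit. For a non-regular system with a rational power we prove only that the limit solutions have compact spectrum.

Section \ref{prel} contains preliminaries. In Section \ref{rad} we extract the free wave, and in Section \ref{rig} we classify the limit solutions. Theorems \ref{A} and \ref{B} are proved in Section \ref{sol}, and Theorem \ref{C} in Section \ref{stab}. The appendix treats the Cauchy problem.

\section{Preliminaries}\label{prel}

\subsection{Hamiltonian structure}

For $\Re\lambda\ge0$ let $\Gamma(\lambda)$ be the matrix with entries
\[
\Gamma_{jj}(\lambda)=\frac{\lambda}{4\pi},\qquad \Gamma_{jk}(\lambda)=-G_\lambda(y_j-y_k)\quad(j\ne k),
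\]
and write $f(q)=(f_j(q_j))_j$. The energy is
\begin{equation}\label{energy}
E(u)=\frac12\|\nabla\phi\|_2^2+\frac12\,\bar q\cdot\Gamma(0)q+\sum_j\Big(\frac{a_j}2|q_j|^2-\frac{\nu_j}{2\sigma_j+2}|q_j|^{2\sigma_j+2}\Big).
\end{equation}
A \emph{solution} is a curve, continuous in $L^2$ and locally bounded in $V$, such that
\begin{equation}\label{weak}
i\frac d{dt}\int uv=\int\nabla\phi\cdot\nabla\phi_v+\big(\Gamma(0)q+f(q)\big)\cdot q_v\qquad\text{for all }v\in V.
\end{equation}
Here $\phi_v$ and $q_v$ are the regular part and the charges of $v$. When $\partial_tu\in L^2$, the function $\phi$ is continuous and an integration by parts gives back \eqref{nls}. The next statement is essentially contained in \cite{ADFT}. A proof that includes the $a_j$ is given in the appendix.

\begin{prop}\label{wp}
For each $u_0\in V$ there is a unique maximal solution. It is continuous in $V$, conserves $M$ and $E$, and exists as long as $\|u(t)\|_V$ stays bounded. It is global and bounded if, for each $j$, either $\nu_j<0$ or $\sigma_j<1$.
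\end{prop}

Taking $L^2$ norms on balls of small radius $\rho$ around the centres gives $|q|\le C(\rho^{-1/2}\|u\|_2+\rho^{1/2}\|\nabla\phi\|_2)$. Hence
\begin{equation}\label{trace}
|q|^2\le C\|u\|_2\|u\|_V .
\end{equation}
For a bounded solution, \eqref{weak} with $v=\overline{u(t)-u(s)}$ and \eqref{trace} give
\begin{equation}\label{holder}
\|u(t)-u(s)\|_2\le C|t-s|^{1/2},\qquad |q(t)-q(s)|\le C|t-s|^{1/4}.
\end{equation}
Testing \eqref{weak} with smooth functions, and then with $G^j_\lambda$ for $\Re\lambda>0$, we obtain
\begin{align}
i\partial_tu&=-\Delta u-\sum_jq_j\delta_{y_j},\label{distr}\\
\Big(i\frac d{dt}+\lambda^2\Big)\int uG_\lambda^j&=\big(\Gamma(\lambda)q+f(q)\big)_j.\label{testG}
\end{align}
The second identity uses $\lambda^2G_0*G_\lambda=G_0-G_\lambda$.

We write $\hat h(\tau)=\int e^{-i\tau t}h(t)\,dt$ and $D=-i\partial_t$. The support of $\hat h$ is the \emph{spectrum} of $h$. Let $1_+$ be the indicator of $t>0$. For a bounded solution, the Laplace transform of \eqref{testG} with $\lambda=\sqrt\tau$ (principal branch) is
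\begin{equation}\label{laplace}
\Gamma(\sqrt\tau)\,\widehat{1_+q}(\tau)+\widehat{1_+f(q)}(\tau)=-i\Big(\int u(0)G^j_{\sqrt\tau}\Big)_j,\qquad\Im\tau<0 .
\end{equation}
The right side is holomorphic off $(-\infty,0]$, and is bounded by $C(\Re\sqrt\tau)^{-1/2}$.

\subsection{Standing waves}

Let $\F$ be the Fourier transform in space. For $c\in\C^N$ put $e(\xi)\cdot c=\sum_jc_je^{-i\xi\cdot y_j}$.

\begin{lemma}\label{gram}
For each $\ep>0$ there is $C_\ep$ such that, for all $k\ge\ep$,
\[
C_\ep^{-1}|c|^2\le\int_{S^2}|e(k\theta)\cdot c|^2d\theta\le4\pi N|c|^2 .
\]
\end{lemma}

\begin{proof}
The matrix of this form has entries $4\pi\sin(k|y_j-y_l|)/(k|y_j-y_l|)$, and it tends to $4\pi I$ as $k\to\infty$. So it suffices to prove that it is definite for each $k>0$. Take orthonormal vectors $n,n'$ such that the numbers $n'\cdot y_j$ are distinct. If $e\cdot c$ vanishes on the sphere of radius $k$, then by analyticity it vanishes at $k(n\cos z+n'\sin z)$ for all $z\in\C$. At $z=iT$ its terms have moduli $|c_j|e^{k\,n'\cdot y_j\sinh T}$. Letting $T\to\infty$ gives $c=0$.
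\end{proof}

By \eqref{distr}, a standing wave with charges $Q$ satisfies $(|\xi|^2+\omega)\F\Phi=e\cdot Q$. If $\omega<0$, Lemma \ref{gram} and $\Phi\in L^2$ force $\Phi=0$. The nonzero standing waves are therefore the functions
\begin{equation}\label{stat}
\Phi=\sum_jQ_jG^j_\lambda,\qquad \omega=\lambda^2,\quad\lambda\ge0,\quad Q\neq0,\qquad \Gamma(\lambda)Q+f(Q)=0,
\end{equation}
where $\sum_jQ_j=0$ is required if $\lambda=0$. They are the nonzero critical points of $E+\frac\omega2M$. Direct computation gives
\begin{equation}\label{action}
M=\sum_{j,k}\frac{e^{-\lambda|y_j-y_k|}}{8\pi\lambda}Q_j\bar Q_k\quad(\lambda>0),\qquad
E+\frac\omega2M=\sum_j\frac{\sigma_j\nu_j}{2\sigma_j+2}|Q_j|^{2\sigma_j+2}.
\end{equation}

\begin{rmk}\label{closed}
Suppose that $\Phi_n\in\M$ converge in distributions and that their charges tend to $Q\ne0$. By \eqref{stat} the $\lambda_n$ are bounded. Hence the limit is $\sum_jQ_jG_\lambda^j$ for some $\lambda$, and $\lambda_n\to\lambda$.
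\end{rmk}

\subsection{Tools from function theory and real geometry}

Let $\C_+=\{\Im z>0\}$ and $h^*(z)=\overline{h(\bar z)}$. Let $\A$ be the space of bounded continuous functions on $\overline{\C_+}$ that are holomorphic in $\C_+$. We use the following classical facts; see \cite{Le} and \cite[Ch.~6, 7]{Bo}.

\begin{itemize}
\item[(F1)] A bounded continuous function on $\R$ has spectrum in $[0,\infty)$ if and only if its Poisson integral belongs to $\A$. If $h\in\A$ and $|h|\le C|z|^\beta$ on $\R$, with $\beta\ge0$, the same bound holds in $\C_+$. If $h\in\A$ vanishes on an interval, then $h\equiv0$.
\item[(F2)] (Krein.) An entire function that is a quotient of bounded holomorphic functions in each of the half-planes $\pm\C_+$ has exponential type.
\item[(F3)] (Paley--Wiener, Ahlfors--Heins.) Let $h\not\equiv0$ be entire of exponential type and bounded on $\R$. Then its spectrum is compact. If $[\alpha,\beta]$ is the convex hull of the spectrum, then as $r\to\infty$ the quantity $r^{-1}\log|h(re^{i\theta})|$ tends to $-\alpha\sin\theta$ for a.e.\ $\theta\in(0,\pi)$, and to $-\beta\sin\theta$ for a.e.\ $\theta\in(-\pi,0)$.
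\end{itemize}

A subset of $\R^n$ is \emph{definable} if it is described by a first-order formula involving real polynomials and the exponential. The relations \eqref{stat} and \eqref{action} are definable. By Wilkie's theorem \cite{Wi}, definable sets form an o-minimal structure. We use these consequences \cite{vdD}.

\begin{itemize}
\item[(F4)] A definable set is a finite union of $C^1$ cells, which can be chosen so that a given definable map is $C^1$ on each. Dimension does not increase under closure or definable maps, and it is at most the dimension of a projection plus the largest dimension of a fibre. A definable family of nonempty sets has a definable selection. Each point in the closure of a definable set is the endpoint of a continuous definable curve in the set. Definable functions of one variable are piecewise monotone.
\end{itemize}

\section{Radiation and limit solutions}\label{rad}

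In this section $u$ is a bounded solution of an arbitrary system. We extend its charges to $t<0$ by $q(t)=q(0)$.

\begin{prop}\label{compact}
There is $u_+\in H^1$ such that $w(t)=u(t)-e^{it\Delta}u_+$ has a subsequence converging in the energy norm along every sequence $t_n\to\infty$. Moreover $\psi(D)q(t)\to0$ as $t\to\infty$, for every $\psi\in C_c^\infty(-\infty,0)$.
\end{prop}

\begin{proof}
\emph{Step 1: the free wave.} Write $\kappa=|\xi|^2$ and $X_\ep=L^2((\ep,\infty),\kappa^{-1/2}d\kappa)$. Since $\F u=\F\phi+\kappa^{-1}e\cdot q$, Duhamel's formula for \eqref{distr} reads
\begin{equation}\label{duh}
e^{it\kappa}\F\phi(t)=\F\phi(0)-\kappa^{-1}e\cdot g_t,\qquad
g_t(\kappa)=e^{it\kappa}q(t)-q(0)-i\kappa\int_0^te^{is\kappa}q(s)\,ds .
\end{equation}
By Lemma \ref{gram} and the bound on $\nabla\phi$, the family $g_t$ is bounded in each $X_\ep$. It is the Fourier transform at $-\kappa$ of the derivative of $s\mapsto q(\min(s,t))$. So it converges to $g(\kappa)=\widehat{\dot q}(-\kappa)$ in distributions, and hence weakly in $X_\ep$.

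Define $u_+$ by $\F u_+=\F\phi(0)-\kappa^{-1}e\cdot g$. On every annulus this is the weak $L^2$ limit of $e^{it\kappa}\F\phi(t)$. By the Riemann--Lebesgue lemma it is also that of $e^{it\kappa}\F u(t)$. Therefore $u_+\in H^1$.

For a bounded continuous function $p$, define the distribution
\[
R_tp(\kappa)=-p(t)-i\kappa\int_0^\infty e^{is\kappa}p(t+s)\,ds .
\]
By \eqref{duh}, the regular part of $w(t)$ has Fourier transform $\kappa^{-1}e\cdot R_tq$. The region $\kappa<3\ep$ contributes $O(\ep^{1/2})$ to $\|w(t)\|_E^2$, uniformly in $t$, because $\|w\|_2$ and $|q|$ are bounded. It is thus enough to show, for each small $\ep$, that $R_{t_n}q$ is precompact in $X_{3\ep}$.

\emph{Step 2: negative frequencies.} Let $\chi$ be smooth, equal to $1$ on $(-\infty,-2\ep]$ and to $0$ on $[-\ep,\infty)$. Put $q^-=\chi(D)q$ and $q^+=q-q^-$. Since $g\in X_\ep$, we have $q^-\in H^{3/4}(\R)$. In particular $q^-$ is continuous and tends to $0$. As $\ep$ is arbitrary, this proves the last assertion of the proposition.

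For $p\in C_c^\infty$ we have $R_tp=\int_0^\infty e^{is\kappa}\dot p(t+s)\,ds$, which vanishes for large $t$. Multiplication by $1_+$ is bounded on $H^{-1/4}$, so $\|R_tp\|_{X_{3\ep}}\le C_\ep\|p\|_{H^{3/4}}$. By density, $R_tq^-\to0$ in $X_{3\ep}$.

\emph{Step 3: the other frequencies.} For $\kappa\ge3\ep$, the multiplier $(1-\chi(\tau))/(\tau+\kappa)$ and its $\kappa$-derivative have integrable kernels. Applying it to $q$ gives a bounded function $p_\kappa$ with $(D+\kappa)p_\kappa=q^+$. Thus
\[
\int_0^Te^{is\kappa}q^+(t+s)\,ds=ip_\kappa(t)-ie^{iT\kappa}p_\kappa(t+T).
\]
The last term tends to $0$ as a distribution in $\kappa$ when $T\to\infty$. Hence
\[
R_tq^+(\kappa)=-\Big(\frac{D(1-\chi(D))}{D+\kappa}\,q\Big)(t).
\]
The matrix $\Gamma(\sqrt\tau)$ differs from $\sqrt\tau/4\pi$ by a rapidly decreasing one. So for $\tau\ge\tau_0$, with $\tau_0$ large, its inverse is a symbol of order $-1/2$. Taking boundary values in \eqref{laplace}, we get
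\[
\hat q=-\Gamma(\sqrt\tau)^{-1}\widehat{1_+f(q)}+b\quad\text{on }(\tau_0,\infty),\qquad |b|+\tau|b'|\le C\tau^{-3/4}.
\]
Decompose $1-\chi=\theta_0+\sum_L\theta(\cdot/L)$, where $\theta_0\in C_c^\infty$, $\theta\in C_c^\infty(\frac12,2)$, and $L\ge2\tau_0$ is dyadic. The term with $\theta_0$ contributes $O(1/\kappa)$ to $R_tq^+$. The kernel of $\theta(\tau/L)\tau(\tau+\kappa)^{-1}\Gamma(\sqrt\tau)^{-1}$ has $L^1$ norm $O(L^{1/2}/(L+\kappa))$, and $f(q)$ is bounded. For $t\ge1$, one integration by parts gives the same bound for the corresponding piece of $b$. Summing over $L$,
\[
|R_tq^+(\kappa)|\le C_\ep\kappa^{-1/2}\qquad(t\ge1,\ \kappa\ge3\ep).
\]
The same argument bounds $\partial_\kappa R_tq^+$. Since $\kappa^{-1/2}\in X_{3\ep}$, the Arzel\`a--Ascoli theorem and dominated convergence show that $\{R_tq^+\}_{t\ge1}$ is precompact in $X_{3\ep}$.
\end{proof}

Let $\Omega$ be the set of limit points of $w(t)$ in the energy norm as $t\to\infty$. The curve $w$ is continuous and bounded in $V$. By Proposition \ref{compact}, $\Omega$ is a nonempty subset of $V$, compact and connected in the energy norm, and the energy distance from $w(t)$ to $\Omega$ tends to $0$. Since $e^{it\Delta}u_+\rightharpoonup0$ in $H^1$, each $\Phi\in\Omega$ is a weak limit in $V$ of some sequence $u(t_n)$. The conservation laws then give
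\begin{equation}\label{balance}
E(\Phi)=E(u(0))-\tfrac12\|\nabla u_+\|_2^2,\qquad M(\Phi)\le M(u(0)).
\end{equation}

We call a solution \emph{nonradiating} if it is defined and bounded in $V$ on all of $\R$ and its time spectrum lies in $[0,\infty)$.

\begin{prop}\label{limit}
Every element of $\Omega$ is the initial value of a nonradiating solution.
\end{prop}

\begin{proof}
Let $w(t_n)\to\Phi$. By \eqref{holder}, along a subsequence $u(t_n+t)\rightharpoonup v(t)$ in $V$ for every $t\in\R$, and the charges converge locally uniformly. So $v$ satisfies \eqref{weak} and is bounded. Also $v(0)=\Phi$, and $v(t)\in\Omega$ for all $t$.

Let $\psi\in C_c^\infty(-\infty,0)$. By Proposition \ref{compact}, the charges of $\psi(D)v$ vanish. By \eqref{distr}, $\psi(D)v=e^{it\Delta}v_0$ for some $v_0\in H^1$. The range of $\psi(D)v$ lies in a multiple of the closed absolutely convex hull of $\Omega$, so it is totally bounded in the energy norm. But a free wave has constant energy norm and tends weakly to $0$. Hence $v_0=0$.
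\end{proof}

\section{Rigidity of nonradiating solutions}\label{rig}

\begin{theo}\label{rigid}
Let $v$ be a nonradiating solution. Then its charges are entire functions with compact spectrum. Moreover:
\begin{itemize}
\item[(a)] either $v$ is a standing wave, or a subsystem has two disjoint standing waves;
\item[(b)] if all the $\sigma_j$ are irrational, then $v$ is a finite sum of pairwise disjoint standing waves.
\end{itemize}
\end{theo}

In this section $q$ denotes the charges of $v$, and $F_j=|q_j|^{2\sigma_j}q_j$ on $\R$.

\subsection{The charge equation in complex time}

By (F1), the Poisson integral of $v$ is a bounded holomorphic function $\C_+\to V$, and $q_j\in\A$. By \eqref{testG} with $\lambda=1$, the spectrum of $f_j(q_j)$ also lies in $[0,\infty)$. Since $\nu_j\ne0$, it follows that $F_j\in\A$.

Convolving \eqref{weak} with the Poisson kernel shows that it holds in $\C_+$, with $a_jq_j-\nu_jF_j$ in place of $f_j(q_j)$. There $v'\in L^2$, so the boundary conditions hold pointwise. Let $H_s(x)=(4\pi s)^{-3/2}e^{-|x|^2/4s}$. By \eqref{distr},
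\[
\partial_s\big[e^{s\Delta}v(z+is)\big]=-\sum_jq_j(z+is)H_s(\cdot-y_j).
\]
Since $\|e^{s\Delta}\|_{L^2\to L^\infty}\to0$ as $s\to\infty$, integration gives
\begin{equation}\label{heat}
v(z,x)=\sum_j\int_0^\infty H_s(x-y_j)\,q_j(z+is)\,ds,\qquad z\in\C_+ .
\end{equation}
Subtract $q_j(z)G_0^j$, using $G_0=\int_0^\infty H_s\,ds$, and let $x\to y_j$. We obtain
\begin{equation}\label{charge}
\Lambda q_j=\nu_jF_j-a_jq_j+\sum_{k\ne j}K_{jk}q_k\qquad\text{in }\C_+,
\end{equation}
where
\[
\Lambda h(z)=\int_0^\infty\frac{h(z)-h(z+is)}{(4\pi s)^{3/2}}\,ds,\qquad
K_{jk}h(z)=\int_0^\infty H_s(y_j-y_k)\,h(z+is)\,ds .
\]
On $e^{i\lambda^2z}$ these operators act as multiplication by $\lambda/4\pi$ and by $G_\lambda(y_j-y_k)$. Note that $H_s(y_j-y_k)$ is integrable in $s$ and vanishes to infinite order at $s=0$.

We also need an integrated form. For $\delta>0$ set
\[
J_\delta h(z)=4\sqrt\pi\int_0^\delta\frac{h(z+is)}{\sqrt s}\,ds,\qquad
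P_\delta h(z)=\frac{\sqrt\delta}\pi\int_\delta^\infty\frac{h(z+is)}{s\sqrt{s-\delta}}\,ds .
\]
For $h\in\A$ and $z\in\C_+$, integration by parts gives $\Lambda h(z)=-2(4\pi)^{-3/2}\int_0^\infty s^{-1/2}\partial_s[h(z+is)]\,ds$. By Fubini's theorem,
\[
J_\delta\Lambda h(z)=-\int_0^\infty\frac2\pi\arcsin\sqrt{\min(1,\delta/s)}\;\partial_s[h(z+is)]\,ds=h(z)-P_\delta h(z).
\]
Therefore
\begin{equation}\label{integ}
q_j=J_\delta\Big(\nu_jF_j-a_jq_j+\sum_{k\ne j}K_{jk}q_k\Big)+P_\delta q_j\qquad\text{on }\overline{\C_+}.
\end{equation}
The function $P_\delta q_j$ is bounded and holomorphic for $\Im z>-\delta$.

\subsection{Analyticity on the real axis}

The nonlinearity need not be smooth at $0$, so the real zeros of the charges require care. We work near $t=0$, which is no restriction. We call $h\in\A$ \emph{flat} if $h=O(|z|^n)$ as $z\to0$ for every $n$. If $q_j\not\equiv0$ we put $W_j=F_j/q_j$. This function is meromorphic in $\C_+$, and equals $|q_j|^{2\sigma_j}$ at the real points where $q_j\neq0$.

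\begin{lemma}\label{nonflat}
If $q_j$ is not flat, then $q_j$ and $W_j$ extend holomorphically to a neighbourhood of $0$.
\end{lemma}

\begin{proof}
Choose $\beta\ge0$, with $\beta+\frac12\notin\mathbb Z$, such that $q_j$ is $O(|z|^\beta)$ but not $O(|z|^{\beta+1/2})$. Let $n$ be the integer part of $\beta+\frac12$. On $\R$ we have $|F_j|\le C|q_j|$. So by (F1), $h=\nu_jF_j-a_jq_j$ satisfies $|h|\le C|z|^\beta$ in $\C_+$. By the Cauchy estimates, $|h^{(k)}(is)|\le C_ks^{\beta-k}$, and
\[
\Big|h(z+is)-\sum_{k\le n}\frac{h^{(k)}(is)}{k!}z^k\Big|\le
\begin{cases}C|z|^{n+1}s^{\beta-n-1},&s\ge2|z|,\\[2pt] C|z|^\beta+C\sum_{k\le n}|z|^ks^{\beta-k},&s\le2|z|.\end{cases}
\]
Integrating against $s^{-1/2}$ shows that $J_1h$ is a polynomial of degree at most $n$ plus $O(|z|^{\beta+1/2})$. The other terms of \eqref{integ} have bounded derivatives of every order in $\C_+$. So $q_j$ has an expansion of the same form, and its polynomial is nonzero by the choice of $\beta$. Thus $q_j=z^mg$, where $m\ge0$ is an integer and $g$ is continuous and nonzero on a small closed upper half-disc.

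By (F1), $F_j=O(|z|^m)$. So $W_j$ is bounded and holomorphic in the open half-disc, with continuous real boundary values on the diameter away from $0$. By reflection and removal of the singularity, it extends to the disc.

On the diameter $W_j=|t|^{2\sigma_jm}|g|^{2\sigma_j}$. Hence $2\sigma_jm$ is an even integer, and $|g|^2$ is real analytic near $0$. The identity $g=|g|^2/g^*$ then continues $g$ to a lower half-disc, and Morera's theorem concludes the proof.
\end{proof}

\begin{lemma}\label{flat}
If $q_j$ is flat, then $q_j\equiv0$.
\end{lemma}

\begin{proof}
Fix $n\ge1$. For $h$ holomorphic near $0$, let $B_nh=(h-p)/z^n$, where $p$ is the Taylor polynomial of $h$ of degree $n-1$. Write $T_sh=h(\cdot+is)$, and let $\|\cdot\|$ be the norm of $L^2(\R)$. We claim that
\begin{equation}\label{carleman}
\|B_nT_sh\|\le\|z^{-n}h\|\qquad\text{for all flat }h\in\A\text{ and }s>0 .
\end{equation}
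Let $\ell$ be the line $\Im z=-s/2$. We have $z^{-n}T_sh=B_nT_sh+p/z^n$, with $\deg p<n$. The first summand lies in the Hardy space $H^2$ above $\ell$, and the second in the one below $\ell$. So they are orthogonal in $L^2(\ell)$. Moreover $|z|=|z+is|$ on $\ell$, and $z^{-n}h\in H^2(\C_+)$. Hence
\[
\|B_nT_sh\|\le\|B_nT_sh\|_{L^2(\ell)}\le\|z^{-n}T_sh\|_{L^2(\ell)}=\|z^{-n}h\|_{L^2(\R+is/2)}\le\|z^{-n}h\|,
\]
which is \eqref{carleman}.

Let $S$ be the set of indices for which $q_j$ is flat. For $j\in S$, the function $F_j$ is flat too, and $\|z^{-n}F_j\|\le C\|z^{-n}q_j\|$. For such $j$ write \eqref{integ} as
\[
q_j=\sum_h\int_0^\infty T_sh\,d\mu_h(s)+Z_j,\qquad Z_j=P_\delta q_j+J_\delta\sum_{k\notin S}K_{jk}q_k .
\]
Here $h$ runs over $F_j$ and the $q_k$ with $k\in S$. Each $\mu_h$ is a measure on $(0,\infty)$ of total variation at most $C\sqrt\delta$.

By Lemma \ref{nonflat}, $Z_j$ is bounded and holomorphic on $\C_+\cup\{|z|<2\rho\}$ for some $\rho=\rho(\delta)>0$; note that this set is invariant under upward translations. The Cauchy estimates give $|B_nZ_j(t)|\le C_\delta\rho^{-n}\min(1,\rho/|t|)$ on $\R$, with $C_\delta$ independent of $n$.

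The Taylor coefficients of $T_sh$ are bounded in $s$, by flatness. It follows that
\[
z^{-n}q_j=\sum_h\int_0^\infty B_nT_sh\,d\mu_h(s)+B_nZ_j+\frac{p}{z^n}
\]
for a polynomial $p$ of degree less than $n$. All the other terms belong to $L^2(\R)$, so $p=0$. By \eqref{carleman}, the finite numbers $x_n=\max_{j\in S}\|z^{-n}q_j\|$ satisfy
\[
x_n\le C\sqrt\delta\,x_n+C_\delta\rho^{-n},
\]
with $C$ independent of $n$ and $\delta$. Fix $\delta$ so that $C\sqrt\delta\le\frac12$. Then $x_n\le2C_\delta\rho^{-n}$ for all $n$, which forces $q_j=0$ on $(-\rho,\rho)$ for $j\in S$. By (F1), $q_j\equiv0$.
\end{proof}

Consequently every $q_j$ is holomorphic near $\overline{\C_+}$. If $q_j\not\equiv0$, then $W_j$ is holomorphic near $\R$ and real on $\R$. By reflection it is meromorphic in $\C$.

\subsection{Absence of complex singularities}

\begin{lemma}\label{entire}
All the $q_j$ and $F_j$ are entire of exponential type, and
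\begin{equation}\label{modulus}
|F_j|=|q_j|^{1+\sigma_j}|q_j^*|^{\sigma_j}\qquad\text{in }\C .
\end{equation}
\end{lemma}

\begin{proof}
Discard the charges that vanish identically. On $\R$ we have $W_j=(q_jq_j^*)^{\sigma_j}$, and hence
\begin{equation}\label{logder}
\frac{q_j'}{q_j}=\frac1{\sigma_j}\frac{W_j'}{W_j}-\frac{(q_j^*)'}{q_j^*}.
\end{equation}
The right side is meromorphic near the closed lower half-plane, with simple poles and real residues. We use \eqref{logder} to continue $q_j$ downwards along a vertical line. Near a pole $z_0$ with residue $\beta$, the function $q_j$ equals $(z-z_0)^\beta$ times a nonvanishing holomorphic function. So the continuation can stop only at a pole whose residue is not a nonnegative integer.

Suppose this happens. Let $z_0$ be the highest point of the line at which it happens for some index. Let $j$ be such an index, and $\beta$ the residue. Put $\varphi_k(s)=q_k(z_0+is)$ for $s>0$. For each $s>0$, all the $q_k$ are bounded and holomorphic in a thin vertical half-strip containing $z_0+i[s,\infty)$. So \eqref{charge} persists along the ray, with $F_j=W_jq_j$.

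Choose an integer $n\ge0$ with $\gamma=n-\beta>0$. We differentiate \eqref{charge} $n$ times in $s$, multiply by $s^{\gamma+1/2}$, and let $s\to0$. There are three kinds of terms.

First, since $\beta\notin\{0,1,2,\dots\}$, we have $\varphi_j^{(n)}(s)=s^{-\gamma}\psi(s)$ with $\psi$ analytic at $0$ and $\psi(0)\ne0$. For small $s$ and all $r>0$,
\[
s^\gamma\big|\varphi_j^{(n)}(s)-\varphi_j^{(n)}(s+sr)\big|\le C\min(1,r).
\]
By scaling and dominated convergence, the term coming from $\Lambda q_j$ tends to
\[
\psi(0)\int_0^\infty\frac{1-(1+r)^{-\gamma}}{(4\pi r)^{3/2}}\,dr,
\]
which is finite and nonzero.

Second, each $\varphi_k^{(n)}$ grows at most like a power of $1/s$ at $0$, and is bounded away from $0$. The kernel of $K_{jk}$ vanishes to infinite order at $0$. So the $n$-th derivative of $K_{jk}q_k$ is bounded on the ray, and these terms tend to $0$.

Third, the $n$-th derivative of $(\nu_jW_j-a_j)q_j$ along the ray is $s^{-\gamma}$ times a function meromorphic at $s=0$. So the modulus of the corresponding term tends to $0$ or to $\infty$.

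These three limits are incompatible. Hence each $q_j$ continues along every vertical line. The continuations agree on overlapping half-strips, so $q_j$ is entire.

Integrating \eqref{logder} gives $|W_j|=|q_jq_j^*|^{\sigma_j}$ in $\C$. Thus $W_j$ and $F_j$ are entire, and \eqref{modulus} holds. Take an integer $m\ge1+1/\sigma_j$. By \eqref{modulus}, $q_j^mq_j^*$ is bounded in $\C_+$, so $q_j^*$ is a quotient of bounded holomorphic functions there. It is bounded in $-\C_+$. By (F2) it has exponential type, and then so do $q_j$ and $F_j$.
\end{proof}

\subsection{Proof of Theorem \ref{rigid}}

If $q\equiv0$, then $v=0$ by \eqref{heat}. Otherwise, for each $q_j\not\equiv0$ let $[\alpha_j,\beta_j]$ be the convex hull of its spectrum, which is compact by (F3). Put $\omega_-=\min\alpha_j\ge0$ and $\omega_+=\max\beta_j$. By \eqref{modulus} and (F3), the convex hull of the spectrum of $F_j$ is
\[
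\big[\alpha_j-\sigma_j(\beta_j-\alpha_j),\ \beta_j+\sigma_j(\beta_j-\alpha_j)\big].
\]
On $\R$, the functions $\Lambda q_k$ and $K_{jk}q_k$ are uniform limits of linear combinations of the functions $q_k(\cdot+is)$. So their spectra lie in that of $q_k$. By \eqref{charge}, the interval above is contained in $[\omega_-,\omega_+]$.

Let $S_\pm$ be the set of indices $j$ for which $\omega_\pm$ belongs to the spectrum of $q_j$. For $j\in S_\pm$ the inclusion forces $\alpha_j=\beta_j$. Therefore
\[
q_j(t)=Q^\pm_je^{i\omega_\pm t},\qquad Q_j^\pm\ne0\qquad(j\in S_\pm).
\]
If $\omega_-=\omega_+$, then \eqref{heat} shows that $v$ is a standing wave.

If $\omega_-<\omega_+$, then $S_-$ and $S_+$ are disjoint. Set $Q_j^\pm=0$ for $j\notin S_\pm$. For $j\in S_-\cup S_+$, restrict the Fourier transform of \eqref{charge} to a small neighbourhood of $\omega_\pm$. Only the charges in $S_\pm$ contribute, and $F_j$ has a single frequency. We get
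\[
\big(\Gamma(\sqrt{\omega_\pm})Q^\pm\big)_j+f_j(Q_j^\pm)=0\qquad(j\in S_-\cup S_+).
\]
This is \eqref{stat} for the subsystem $S_-\cup S_+$. If $\omega_-=0$, the profile $\sum_j Q_j^-G_0^j$ belongs to $L^2$, because by \eqref{heat} it is the distributional limit of $v(is)$ as $s\to\infty$. So this subsystem has two disjoint standing waves, which proves (a).

Now let $\sigma_j$ be irrational and $q_j\not\equiv0$. A zero of $q_jq_j^*$ of order $m\ge1$ would be a zero of the entire function $W_j$ of order $\sigma_jm$, which is impossible. So $q_j$ has no zeros. Being of exponential type and bounded on $\R$, it equals $Q_je^{i\omega_jt}$. If this holds for all $j$, group the centres by frequency. Then \eqref{charge} splits into one equation \eqref{stat} for each frequency, and \eqref{heat} expresses $v$ as the sum of the corresponding waves. A component of frequency $0$ lies in $L^2$, because all the others do. This proves (b). \qed

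\section{Soliton resolution}\label{sol}

\subsection{Proof of Theorem \ref{A}}

Take $u_+$ and $\Omega$ from Section \ref{rad}, and let $\Phi(t)$ be a point of $\Omega$ closest to $w(t)$. Parts (a) and (c) follow from \eqref{balance}, Proposition \ref{limit} and Theorem \ref{rigid}.

For (b), let $\Psi_1,\Psi_2$ be disjoint standing waves of a subsystem. Then $u=e^{i\omega_1t}\Psi_1+e^{i\omega_2t}\Psi_2$ is a bounded solution of that subsystem. Suppose that \eqref{res} holds with $\Phi(t)\in\M$, and let $t_n=2\pi n/|\omega_1-\omega_2|$. Then $e^{-i\omega_1t_n}\Phi(t_n)\to\Psi_1+\Psi_2$ in distributions, and the charges converge. By Remark \ref{closed}, $\Psi_1+\Psi_2=\sum_jQ_jG^j_\lambda$ for a single $\lambda$. Applying $\Delta$ away from the centres gives
\[
\omega_1\Psi_1+\omega_2\Psi_2=\lambda^2(\Psi_1+\Psi_2).
\]
Since $\Psi_1$ and $\Psi_2$ are linearly independent, $\omega_1=\omega_2$, a contradiction. \qed

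\subsection{Proof of Theorem \ref{B}}

Suppose that a subsystem has two disjoint standing waves. Let $S$ and $T$ be the sets of centres where their charges are nonzero, labelled so that $n=|S|\le|T|$. Let $(\lambda,Q)$ be the parameters of the wave carried by $S$. Equation \eqref{stat} at the centres of $T$ says that
\begin{equation}\label{node}
\sum_{j\in S}Q_jG_\lambda(y_k-y_j)=0\qquad(k\in T).
\end{equation}

(a) Since $G_\lambda>0$, \eqref{node} requires $n\ge2$. Hence $N\ge4$.

(b) Fix $S$, $T$ and the positions $(y_j)_{j\in S}$. Let $X$ be the definable set of pairs $(\lambda,c)\in[0,\infty)\times\R^S$ such that either
\begin{itemize}
\item[(i)] $|c|=1$ and some $c_j$ vanishes, or
\item[(ii)] no $c_j$ vanishes, and $\Gamma(\lambda)c+f(c)=0$ for the subsystem $S$.
\end{itemize}
In \eqref{node} we may replace $Q$ by some $c$ with $(\lambda,c)\in X$. Indeed, if $Q$ is a phase times a real vector, that vector satisfies (ii). Otherwise $\Re Q$ and $\Im Q$ are independent, and a real combination of them satisfies (i).

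We claim that each fibre of $X$ over $\lambda$ has dimension at most $n-2$. This is clear for (i). If it failed for (ii), the fibre would contain a $C^1$ manifold of dimension $n-1\ge1$. On this manifold the Jacobian matrix
\[
\Gamma(\lambda)+\operatorname{diag}\big(a_j-(2\sigma_j+1)\nu_j|c_j|^{2\sigma_j}\big)
\]
would have rank at most one. Its off-diagonal entries are nonzero constants. If $n\ge3$ they determine the diagonal, and hence each $|c_j|$, a contradiction.

If $n=2$, say $S=\{1,2\}$, put $G=G_\lambda(y_1-y_2)$, $A_j=a_j+\lambda/4\pi$ and $\zeta=c_2/c_1$. The equations in (ii) become
\[
\nu_1|c_1|^{2\sigma_1}=A_1-G\zeta,\qquad \nu_2|c_2|^{2\sigma_2}=A_2-G/\zeta .
\]
So $\zeta$ takes infinitely many values on the manifold. The determinant vanishes when
\[
\big((2\sigma_1+1)G\zeta-2\sigma_1A_1\big)\big((2\sigma_2+1)G/\zeta-2\sigma_2A_2\big)=G^2 .
\]
As an identity in $\zeta$, this forces $A_1=A_2=0$ and $(2\sigma_1+1)(2\sigma_2+1)=1$, which is false. The claim follows, and so $\dim X\le n-1$.

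For $(\lambda,c)\in X$, the function $\sum_{j\in S}c_jG^j_\lambda$ is real analytic away from its poles and is not identically zero. Its zero set has dimension at most $2$. By (F4), the positions $(y_k)_{k\in T}$ allowed by \eqref{node} form a set of dimension at most
\[
n-1+2|T|<3|T| .
\]
There are finitely many choices of $S$ and $T$. So the non-regular configurations form a definable set of dimension less than $3N$, and its closure is a null set.

(c) Let all centres have parameters $a$, $\nu>0$ and $\sigma$. Put $y_{1,2}=(\pm1,0,0)$ and $y_{3,4}=(0,\pm1,0)$, and place any remaining centres on the third axis. For large $\lambda$ define $A_\lambda>0$ by
\[
\nu A_\lambda^{2\sigma}=a+\frac\lambda{4\pi}+\frac{e^{-2\lambda}}{8\pi}.
\]
The function $A_\lambda(G^1_\lambda-G^2_\lambda)$ vanishes at all the other centres and solves \eqref{stat}. The same is true of $A_\mu(G^3_\mu-G^4_\mu)$. For $\lambda\ne\mu$ these standing waves are disjoint. By the proof of Theorem \ref{A}(b), the solution
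\[
e^{i\lambda^2t}A_\lambda(G^1_\lambda-G^2_\lambda)+e^{i\mu^2t}A_\mu(G^3_\mu-G^4_\mu)
\]
violates \eqref{res}. \qed

\subsection{Convergence of the frequency}

\begin{prop}\label{freq}
Fix the positions and the powers. For all $p=(a_j,\nu_j)_j$ outside a closed null subset of $\R^{2N}$, the following holds in the situation of Theorem \ref{A}(a). Each $|q_j(t)|$ has a limit, and either $\Omega=\{0\}$ or all the elements of $\Omega$ have the same frequency.
\end{prop}

\begin{proof}
Write $\rho_j=|Q_j|^2$. Let $B$ be the definable set of those $p$ for which $(\omega,\rho)$ takes infinitely many values on the nonzero standing waves of some fixed energy. Suppose $p\notin B$. Then $\rho$ is continuous with finite range on the connected set $\Omega$, so it is constant. If $\rho\neq0$, the same holds for $\omega$, by Remark \ref{closed}. It remains to show that $B$ has empty interior.

Suppose not. By (F4), there is a $C^1$ family of nonzero standing waves, indexed by $(p,s)$ in an open box, with the following properties. The energy depends only on $p$; one coordinate of $(\omega,\rho)$ equals $s$; and either $\omega>0$ throughout or $\omega\equiv0$. Since standing waves are critical points of $E+\frac\omega2M$,
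\[
dE+\frac\omega2\,dM=\sum_j\Big(\frac{\rho_j}2\,da_j-\frac{\rho_j^{\sigma_j+1}}{2\sigma_j+2}\,d\nu_j\Big).
\]
In particular $\omega\,\partial_sM=0$. In either case, $\rho_j$ and $\rho_j^{\sigma_j+1}$ are affine functions of $\omega$, with coefficients independent of $s$. By the strict convexity of $x^{\sigma_j+1}$, $\rho_j$ is independent of $s$. By \eqref{action} and $M>0$, so is $\omega$. This contradicts the choice of $s$.
\end{proof}

\section{Orbital and asymptotic stability}\label{stab}

We prove Theorem \ref{C}. Let $d(v)$ be the distance in $V$ from $v$ to $\mathscr O(\Phi)$. The orbit is compact, so $d$ is weakly sequentially lower semicontinuous. The same is true of $E$ and $M$.

(a) Suppose that $\Phi$ is unstable. For any small $\ep>0$, evaluating solutions at their exit times gives a sequence $v_n$ with
\[
d(v_n)=\ep,\qquad M(v_n)\to M(\Phi),\qquad E(v_n)\to E(\Phi).
\]
A weak limit $v$ satisfies $d(v)\le\ep$, $M(v)\le M(\Phi)$ and $E(v)\le E(\Phi)$. Let $c=(M(\Phi)/M(v))^{1/2}\ge1$. Since $E'(\Phi)\Phi=-\omega M(\Phi)<0$, the function $s\mapsto E(sv)$ is strictly decreasing on $[1,c]$ if $\ep$ is small. Strict minimality, applied to $cv$, then forces $c=1$ and $v\in\mathscr O(\Phi)$. The convergence of $M$ and $E$ now gives strong convergence of $v_n$ to $v$ along a subsequence. This contradicts $d(v_n)=\ep$.

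(b) A solution that stays within $\ep$ of the orbit is bounded, so Theorem \ref{A} applies. The elements of $\Omega$ are weak limits of $u(t_n)$, so they also lie within $\ep$ of the orbit. This is asymptotic stability.

Suppose that $\Phi$ is not a local minimizer. Choose data tending to $\Phi$, with mass $M(\Phi)$ and energy less than $E(\Phi)$. Pick an element of each of the corresponding sets $\Omega$, and adjust its phase. By \eqref{balance} and orbital stability, we obtain standing waves $\Phi_n\to\Phi$ with
\begin{equation}\label{below}
M(\Phi_n)\le M(\Phi),\qquad E(\Phi_n)<E(\Phi).
\end{equation}
By Remark \ref{closed}, their parameters $(\lambda_n,Q_n)$ tend to those of $\Phi$. The conditions \eqref{stat} and \eqref{below} are definable. By (F4), there is a continuous curve of standing waves $\Phi_s$, $0\le s<s_0$, which starts at $\Phi$ and satisfies \eqref{below} for $s>0$. We may assume that it is $C^1$ for $s>0$ and that $M(\Phi_s)$ is monotone, hence nonincreasing. Then
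\[
\frac d{ds}E(\Phi_s)=-\frac{\omega_s}2\,\frac d{ds}M(\Phi_s)\ge0 .
\]
So $E(\Phi_s)\ge E(\Phi)$, contradicting \eqref{below}.

(c) The real symmetric matrix $L=\Gamma(\lambda)+\operatorname{diag}(a_j-\nu_j|Q_j|^{2\sigma_j})$ has negative off-diagonal entries, and $LQ=0$. The vector $Q$ has entries of both signs. By the Perron--Frobenius theorem, $0$ is not the lowest eigenvalue of $L$. So $c\cdot Lc<0$ for some $c\in\R^N$. The vector $i\sum_jc_jG^j_\lambda$ is tangent at $\Phi$ to the sphere of constant mass. The second variation of $E+\frac\omega2M$ in this direction is $c\cdot Lc$. Hence $\Phi$ is not a local minimizer, and it is unstable by (b).

Finally, let $\Phi$ be a local minimizer. Any nearby state with the same mass and energy is again a local minimizer, and hence a standing wave. If the orbit is isolated, $\Phi$ is therefore a strict local minimizer. The equivalence follows from (a) and (b). \qed

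\begin{rmk}
In the model of \cite{ANO}, where $N=1$, $a_1=0$ and $\nu_1>0$, formula \eqref{action} gives
\[
E(\Phi_\omega)=\frac{\sigma-1}{\sigma+1}\,\frac{\sqrt\omega}{16\pi}\Big(\frac{\sqrt\omega}{4\pi\nu}\Big)^{1/\sigma}.
\]
For $0<\sigma<1$ this is strictly monotone in $\omega$. So for every finite energy solution, $\Omega$ is $\{0\}$ or lies in a single orbit, whose frequency is determined by \eqref{balance}.
\end{rmk}

\appendix
\section{The Cauchy problem}

We prove Proposition \ref{wp}. First replace $|z|^{2\sigma_j}$ by $\min(|z|,R)^{2\sigma_j}$ in $f_j$, and modify $E$ accordingly. Then $f$ is globally Lipschitz. By \eqref{trace}, $E+CM$ is comparable to $\|\cdot\|_V^2$ for large $C$.

\emph{Existence.} Take Galerkin approximations in increasing finite-dimensional subspaces of $V$ that contain $u_0$, are closed under conjugation, and have dense union. They conserve $M$ and $E$, so they are bounded in $V$ and satisfy \eqref{holder} uniformly. A subsequence converges weakly at each time, with locally uniform convergence of the charges. The limit is a global bounded solution with $E(u(t))\le E(u_0)$.

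\emph{Uniqueness.} Let two bounded solutions have the same datum, and let $q,\tilde q$ be their charges. On the line $\Im\tau=-\mu$, with $\mu$ large, we have $\|\Gamma(\sqrt\tau)^{-1}\|\le C\mu^{-1/2}$. So \eqref{laplace} and Plancherel's theorem give
\[
\|e^{-\mu t}(q-\tilde q)\|_{L^2(0,\infty)}\le C\mu^{-1/2}\|e^{-\mu t}(q-\tilde q)\|_{L^2(0,\infty)} .
\]
Hence $q=\tilde q$, and the solutions coincide by \eqref{distr}. A solution on a compact interval can be prolonged to a bounded one, so uniqueness also holds locally.

\emph{Conservation laws.} Mass is conserved because $u\in L^\infty_{\rm loc}(V)$ and $\dot u\in L^\infty_{\rm loc}(V')$, so that \eqref{weak} can be tested with $\bar u$. Uniqueness and the symmetry $u(t)\mapsto\bar u(-t)$ turn the energy inequality into an equality. Then $\|u(t)\|_V$ is continuous, and weak continuity improves to continuity in $V$.

\emph{Removing the truncation.} Take $R=\|u_0\|_V+1$. By \eqref{holder}, $|q(t)|<R$ for a time that depends only on a bound for $\|u_0\|_V$. This gives the local solution of \eqref{nls} and the continuation criterion. Finally, \eqref{trace} gives $|q_j|^{2\sigma_j+2}\le C\|u\|_V^{\sigma_j+1}$ at fixed mass. If $\sigma_j<1$ whenever $\nu_j>0$, the conservation laws therefore bound $\|u(t)\|_V$. \qed

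\begin{thebibliography}{99}

\bibitem{ADFT} R.~Adami, G.~Dell'Antonio, R.~Figari and A.~Teta. The Cauchy problem for the Schr\"odinger equation in dimension three with concentrated nonlinearity. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 20:477--500, 2003.

\bibitem{ANO} R.~Adami, D.~Noja and C.~Ortoleva. Orbital and asymptotic stability for standing waves of a NLS equation with concentrated nonlinearity in dimension three. \emph{J. Math. Phys.} 54:013501, 2013. arXiv:1207.5677.

\bibitem{ANO2} R.~Adami, D.~Noja and C.~Ortoleva. Asymptotic stability for standing waves of a NLS equation with subcritical concentrated nonlinearity in dimension three: neutral modes. \emph{Discrete Contin. Dyn. Syst.} 36:5837--5879, 2016.

\bibitem{Bo} R.~P.~Boas. \emph{Entire Functions}. Academic Press, 1954.

\bibitem{BKKS} V.~S.~Buslaev, A.~I.~Komech, E.~A.~Kopylova and D.~Stuart. On asymptotic stability of solitary waves in Schr\"odinger equation coupled to nonlinear oscillator. \emph{Comm. Partial Differential Equations} 33:669--705, 2008.

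\bibitem{CFN} R.~Carlone, R.~Figari and C.~Negulescu. The quantum beating and its numerical simulation. arXiv:1610.00379.

\bibitem{CL} T.~Cazenave and P.-L.~Lions. Orbital stability of standing waves for some nonlinear Schr\"odinger equations. \emph{Comm. Math. Phys.} 85:549--561, 1982.

\bibitem{Co} A.~Comech. Solutions with compact time spectrum to nonlinear Klein--Gordon and Schr\"odinger equations and the Titchmarsh theorem for partial convolution. \emph{Arnold Math. J.} 5:315--338, 2019.

\bibitem{CCLR} O.~Costin, R.~D.~Costin, J.~L.~Lebowitz and A.~Rokhlenko. Evolution of a model quantum system under time periodic forcing: conditions for complete ionization. \emph{Comm. Math. Phys.} 221:1--26, 2001.

\bibitem{Cu} S.~Cuccagna. On instability of excited states of the nonlinear Schr\"odinger equation. \emph{Physica D} 238:38--54, 2009. arXiv:0801.4237.

\bibitem{CM} S.~Cuccagna and M.~Maeda. On small energy stabilization in the NLS with a trapping potential. \emph{Anal. PDE} 8:1289--1349, 2015. arXiv:1309.0655.

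\bibitem{vdD} L.~van den Dries. \emph{Tame Topology and O-minimal Structures}. Cambridge University Press, 1998.

\bibitem{GSS} M.~Grillakis, J.~Shatah and W.~Strauss. Stability theory of solitary waves in the presence of symmetry, I. \emph{J. Funct. Anal.} 74:160--197, 1987.

\bibitem{KK1} A.~I.~Komech and A.~A.~Komech. Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field. \emph{Arch. Ration. Mech. Anal.} 185:105--142, 2007. arXiv:math/0609013.

\bibitem{KK2} A.~I.~Komech and A.~A.~Komech. On global attraction to solitary waves for the Klein--Gordon field coupled to several nonlinear oscillators. \emph{J. Math. Pures Appl.} 93:91--111, 2010. arXiv:math/0702660.

\bibitem{KKo} A.~I.~Komech and E.~A.~Kopylova. Attractors of Hamilton nonlinear partial differential equations. arXiv:1907.06998.

\bibitem{Ko} E.~A.~Kopylova. On global attraction to solitary waves for Klein--Gordon equation with concentrated nonlinearity. arXiv:1611.09882.

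\bibitem{Le} B.~Ya.~Levin. \emph{Lectures on Entire Functions}. American Mathematical Society, 1996.

\bibitem{LS} B.~Liu and A.~Soffer. The large time asymptotics of nonlinear multichannel Schr\"odinger equations. arXiv:2501.07732.

\bibitem{So} A.~Soffer. Existence of nontrivial weakly localized asymptotic states for focusing NLS. arXiv:2612.38164.

\bibitem{Tao} T.~Tao. A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations. \emph{Dyn. Partial Differ. Equ.} 4:1--53, 2007.

\bibitem{Te} L.~Tentarelli. A general review on the NLS equation with point-concentrated nonlinearity. arXiv:2304.09086.

\bibitem{Wi} A.~J.~Wilkie. Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function. \emph{J. Amer. Math. Soc.} 9:1051--1094, 1996.

\end{thebibliography}

\end{document}
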